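\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{cl}{Claim}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sing}{Sing}
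\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\title[Cotangent cohomology of klt singularities]
{Vanishing of cotangent cohomology for klt singularities
and extensions of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the obstruction space $T^2$ of an isolated klt singularity
vanishes if the log canonical threshold of its maximal ideal exceeds $7/2$.
It follows that the cone over a Fano manifold $V$, taken with respect to a
globally generated line bundle $L$ with $-K_V=rL$ and $r\ge4$, is
unobstructed. This yields the converse of the Zak--L'vovsky theorem for all
projectively normal Fano manifolds of index at least four.
\end{abstract}

\maketitle

\section{Introduction}

It is a classical problem to decide which projective varieties are linear
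sections of other varieties. A smooth nondegenerate variety
$V\subsetneq\PP^N$ is called \textit{$m$-extendable} if it is the section by
$\PP^N$ of a variety of dimension $\dim V+m$ in $\PP^{N+m}$ that is not a
cone, and \textit{extendable} if it is $1$-extendable. The basic invariant is
\[
\alpha(V)=h^0(V,\mathcal N_{V/\PP^N}(-1))-N-1\ge0 .
\]

\begin{thm}[see \cite{Lo}]\label{ZL}
Let $V\subsetneq\PP^N$ be a smooth nondegenerate complex variety that is not
a quadric.
\begin{enumerate}
\item[\textup{(1)}] \textup{(\cite{Za}, \cite{Lv})} If $\alpha(V)=0$, then
$V$ is not extendable. If $H^0(\mathcal N_{V/\PP^N}(-2))=0$, then $V$ is not
$(\alpha(V)+1)$-extendable.
\item[\textup{(2)}] \textup{(\cite{Wa}, \cite{ABS}, \cite{CDS})} Suppose that
$V$ is a canonical curve or a linearly normal K3 surface, of genus at least
$11$ and Clifford index at least $3$. If $\alpha(V)>0$, then $V$ is
$\alpha(V)$-extendable.
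\end{enumerate}
\end{thm}

We consider the higher-dimensional form of the problem solved by (2): does
the converse of (1) hold for Fano manifolds? The number $\alpha(V)$ counts
first order deformations of the cone over $V$ of weight $-1$, so one has to
control the obstruction space $T^2$ of this cone. The Akizuki--Nakano
vanishing theorem kills $T^2$ in weights greater than $-r$ when
$\omega_V\cong\sO_V(-r)$, but obstructions to extending $V$ can a priori occur
in every weight $\le-2$.

To our knowledge, unobstructedness of such cones has been established only
when the Fano manifold, or the structure of its equations, is explicitly
known. For Grassmannians and isotropic Grassmannians, vanishing theorems for
the cotangent cohomology $T^i$ were deduced from Bott's theorem in \cite{Sv}
and \cite{CI}. The unobstructedness theorems of \cite{FL}, \cite{Fr},
\cite{Te} and \cite{Im} concern compact Fano and Calabi--Yau varieties, and
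not the singularities themselves. An isolated canonical singularity can be
obstructed \cite{Al}, and deformation spaces of general isolated
singularities are arbitrarily bad \cite{Va}.

Our main result shows that one numerical condition rules out obstructions.
For a closed point $x$ of a klt variety $X$, let $c(X,x)$ denote the log
canonical threshold of the maximal ideal $\m_x$.

\begin{thm}[Theorem \ref{smoothable}, Theorem \ref{vanishing}]\label{main}
Let $(X,x)$ be an isolated klt singularity in characteristic zero.
\begin{enumerate}
\item[\textup{(1)}] If $X$ is Gorenstein and smoothable and $c(X,x)>5/2$, then
$X$ is unobstructed.
\item[\textup{(2)}] One has $T^i_X=0$ for all integers $i$ with
$2\le i<c(X,x)-3/2$. In particular, $X$ is unobstructed if $c(X,x)>7/2$.
\end{enumerate}
\end{thm}

For a cone over a Fano manifold, $c(X,x)$ is the index. We obtain the
following, with no restriction on dimension, codimension or Picard number.

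\begin{thm}[Corollary \ref{Fano}, Theorem \ref{extension}]
Let $V$ be a Fano manifold other than a projective space, and let $L$ be a
globally generated line bundle with $\omega_V^{-1}\cong L^{r}$ and $r\ge4$.
\begin{enumerate}
\item[\textup{(1)}] The cone over $(V,L)$ is unobstructed, and
$H^i(V,\Theta_V\otimes L^m)=0$ for $2\le i\le r-2$ and all $m\in\Z$.
\item[\textup{(2)}] Suppose that $L$ gives a projectively normal embedding and
that $V$ is not a quadric. Then $V$ is extendable if and only if
$\alpha(V)>0$, and in that case it is $\alpha(V)$-extendable.
\end{enumerate}
\end{thm}

Here $\alpha(V)=-\chi(\Theta_V\otimes L^{-1})$, so extendability is decided by
Chern numbers. The vanishing in (1) can fail for $i=r$. We do not settle the
remaining degree $i=r-1$, nor the extension problem for $r\le3$.

The proof goes through positive characteristic. The space $T^1_X$ has a
submodule $T^+_X$ coming from logarithmic $(\dim X-1)$-forms on a resolution,
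which was studied in \cite{NS} and \cite{FL}. In \S\ref{lifting} we express
the elements of $T^+_X$ by means of the Cartier operator and deduce that they
extend along every family with smooth base. In \S\ref{unobstructed} we show
that every first order deformation extends at a generic point of the
obstructed locus of a smoothing component, so that this locus is empty.

Several ingredients are borrowed. The descending induction in
Proposition \ref{twisted} is that of Hara \cite{Ha} and Mehta--Srinivas
\cite{MS}. The Cartier sequences on the smooth locus of a singular variety
were applied to deformation theory in \cite{ST}. The passage from Frobenius
splittings of the fibers to a Frobenius lift on a moduli space is due to
Achinger--Zdanowicz \cite{AZ} (see also \cite{Zd}). The relation between $T^2$
and smoothings of a hyperplane section goes back to \cite{GL} and \cite{BC}.

\begin{notation}
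The letter $k$ denotes an algebraically closed field of characteristic zero.
Results quoted over $\mathbb C$ hold over $k$ by the Lefschetz principle.
An \textit{isolated singularity} $(X,x)$ is a normal affine variety $X$ with a
closed point $x$ such that $X\setminus\{x\}$ is smooth, and we shrink $X$
around $x$ freely. It is \textit{unobstructed} if its deformation functor is
smooth. Tangent sheaves are denoted by $\Theta$.
\end{notation}

\section{Preliminaries}

\subsection{Log canonical thresholds}
A \textit{good resolution} of an isolated singularity $(X,x)$ is a blow-up
$\pi:Y\to X$ of an $\m_x$-primary ideal such that $Y$ is smooth and
$E=\pi^{-1}(x)_{\rm red}$ has simple normal crossings. Given an
$\m_x$-primary ideal $\fa$, we can choose $\pi$ with $\fa\sO_Y=\sO_Y(-G)$ for
a divisor $G$. If $X$ is Gorenstein and klt, then $\lct(\fa)>2$ is equivalent
to $K_{Y/X}\ge2G$.

\begin{lem}\label{lct}
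Let $x$ be a closed point of a Gorenstein variety $X$.
\begin{enumerate}
\item[\textup{(1)}] If $X$ is klt and $c(X,x)>1$, then a general hyperplane
section $H$ through $x$ is klt near $x$, and $c(H,x)\ge c(X,x)-1$.
In particular, $c(X,x)\le\dim X$.
\item[\textup{(2)}] If a Cartier divisor $H\ni x$ is klt, then $X$ is klt near
$x$ and $c(X,x)\ge c(H,x)+1$.
\item[\textup{(3)}] If $X$ is klt and $c(X,x)>5/2$, then $\lct(\fa)>2$ for
every $\m_x$-primary ideal $\fa$ of colength at most $2$.
\item[\textup{(4)}] In a flat family of pointed normal Gorenstein varieties,
the condition of being klt at the marked point with $c>5/2$ is open.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from Bertini's theorem and adjunction on a log resolution of
$\m_x$. Inversion of adjunction \cite[Theorem 5.50]{KM} says that
$(X,H+\fa^t)$ is plt near $H$ if $(H,(\fa\sO_H)^t)$ is klt. This gives (2),
and it gives (4) over a smooth curve. The general case of (4) follows, as the
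condition is constructible by generic resolution.

For (3), take a general $z\in\m_x$ and put $H=\{z=0\}$. Then $\fa\sO_H$ is the
maximal ideal of $x\in H$, and $c(H,x)>3/2$. Hence $(X,H+\fa^{3/2})$ is plt.
The log discrepancy over $X$ of any divisorial valuation $v$ centered at $x$
is therefore greater than $v(z)+\frac32v(\fa)$. This is at least $2v(\fa)$
because $z^2\in\fa$.
\end{proof}

We use two vanishing theorems.

\begin{thm}\label{local vanishing}
Let $\pi:Y\to X$ be a good resolution of an isolated singularity of dimension
$n\ge2$.
\begin{enumerate}
\item[\textup{(1)}] \textup{(\cite[Theorem 2]{St})}
$H^j(Y,\Omega^i_Y(\log E)(-E))=0$ for $i+j>n$.
\item[\textup{(2)}] \textup{(\cite[Theorem B]{MOP})} If $X$ has rational
singularities, then $H^{n-1}(Y,\Omega^1_Y(\log E))=0$.
\end{enumerate}
\end{thm}

\subsection{Cotangent cohomology}
We write $T^i(R/A,M)=\operatorname{Ext}^i_R(L_{R/A},M)$, where $L_{R/A}$ is
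the cotangent complex \cite{Il}. For an affine scheme $X=\Spec R$ over its
ground field $K$, we put $T^i_X=T^i(R/K,R)$.

By a \textit{family} over a Noetherian ring $A$ we mean a flat morphism
$\sX=\Spec\sR\to\Spec A$ of finite type whose fibers are Gorenstein of pure
dimension $n\ge3$ and whose non-smooth locus is finite over $A$. For an
$A$-module $M$, set
\[
T^i(M)=T^i(\sR/A,\sR\otimes_AM).
\]
This is the cohomology of $C^\bullet\otimes_AM$ for a complex $C^\bullet$ of
finite free $\sR$-modules. If $M$ is a module over an $A$-algebra $A'$, then
$T^i(M)$ may equally be computed from the family $\sX\otimes_AA'$. For
$i\ge1$ it is supported on the non-smooth locus, so it is a finite $A$-module
when $M$ is. Let $\sU\subseteq\sX$ be the smooth locus over $A$. For finite
$M$, the module $\sR\otimes M$ has depth at least $n$ along
$\sX\setminus\sU$, and hence
\begin{equation}\label{punctured}
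T^i(M)\cong H^i(\sU,\Theta_{\sU/A}\otimes_AM)\qquad(i\le n-2).
\end{equation}
For the same reason $T^i_X\cong H^i(X\setminus\{x\},\Theta_X)$ for
$i\le\dim X-2$ if $(X,x)$ is any Cohen--Macaulay isolated singularity.

\subsection{Versal families}
Suppose that $A$ is of finite type over a Noetherian ring $S$. The
transitivity triangle for $S\to A\to\sR$ gives maps
\[
\rho_0:\Der_S(A,M)\to T^1(M),\qquad \rho_1:T^1(A/S,M)\to T^2(M).
\]
The first is the Kodaira--Spencer map. The second sends a square-zero
extension of $A$ by $M$ to the obstruction to lifting the family over it.

\begin{defn}
The family is \textit{versal over $S$} if $\rho_0$ is surjective and $\rho_1$
is injective for all finite $A$-modules $M$, and hence for all $A$-modules.
\end{defn}

The next lemma is a form of Artin's openness of versality \cite{Ar}. We
include a proof because we need it in mixed characteristic.

\begin{lem}\label{open}
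Let $\Omega\subseteq\Spec A$ be the set of primes $\fp$ such that $\rho_0$ is
surjective and $\rho_1$ is injective for $M=\kappa(\fp)$. Then $\Omega$ is
open, and the family is versal over $S$ on every affine open subset of
$\Omega$.
\end{lem}

\begin{proof}
The maps $\rho_i$ are induced by a morphism of complexes. Its cone provides a
half exact $A$-linear functor $D$ with exact sequences
$0\to\Coker\rho_0\to D(M)\to\Ker\rho_1\to0$. This functor commutes with
localization and preserves finite modules.

Let $\fp\in\Omega$. We show that $D(M)=0$ for every finite $A_\fp$-module $M$,
by induction on $\dim M$. By half exactness we may assume that
$M=A_\fp/\mathfrak q$ for a non-maximal prime $\mathfrak q$. For
$a\in\fp\setminus\mathfrak q$, the sequence
$D(M)\xrightarrow{a}D(M)\to D(M/aM)=0$ is exact, and Nakayama's lemma applies.
This proves the second assertion and shows that $\Omega$ is stable under
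generization.

By generic freeness over $A/\fp$, there is a dense open subset of $V(\fp)$
over which the sources and targets of $\rho_0$ and $\rho_1$ for $M=A/\fp$ are
free and commute with base change, and both maps have constant rank. This
subset lies in $\Omega$. Thus $\Omega$ is open.
\end{proof}

Let $(X,x)$ be a Gorenstein isolated singularity of dimension $n\ge3$. By
Elkik and Artin (\cite{El}, \cite[Example 4.5]{Ar}), there is a family
$\sX\to B=\Spec\Lambda$, with $\Lambda$ of finite type over $k$, that is
formally versal at a point $0\in B$ and whose fiber over $0$ has a single
singular point, \'etale locally isomorphic to $(X,x)$. By Lemma \ref{open} we
may assume that it is versal over $k$. Then $X$ is unobstructed if and only if
$B$ is smooth at $0$. If $X$ is smoothable, then the generic fiber over some
irreducible component of $B$ through $0$ is smooth.

\subsection{Cartier operator}
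Let $\sU$ be smooth of relative dimension $n$ over an $\mathbb F_p$-algebra
$A$, and let $F:\sU\to\sU'=\sU\otimes_AF_*A$ be the relative Frobenius
morphism. The boundaries $B^i$ and the cycles $Z^i$ of
$F_*\Omega^\bullet_{\sU/A}$ are locally free, commute with base change, and
fit into exact sequences
\begin{gather}
0\to Z^i\to F_*\Omega^i_{\sU/A}\to B^{i+1}\to0,\label{C1}\\
0\to B^i\to Z^i\xrightarrow{\ C\ }\Omega^i_{\sU'/F_*A}\to0\label{C2}
\end{gather}
(see \cite[Theorem 7.2]{Ka}). The connecting map of \eqref{C1}, followed by
$C$, defines
\[
\gamma:H^0(\sU',B^n)\to H^1(\sU',Z^{n-1})\to H^1(\sU',\Omega^{n-1}_{\sU'/F_*A}).
\]

There is a logarithmic variant \cite[\S3]{Ha}. Let $E$ be a simple normal
crossing divisor on a smooth variety $Y$ over a perfect field, and let
$\Delta$ be a $\mathbb Q$-divisor with support $E$ and coefficients in
$(0,1)$. Then the Cartier operator identifies the $i$-th cohomology sheaf of
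$F_*\bigl(\Omega_Y^\bullet(\log E)(-\lceil p\Delta\rceil)\bigr)$ with
$\Omega^i_Y(\log E)(-E)$.

To \textit{reduce to characteristic $p\gg0$} means to spread out the given
data over a sufficiently large smooth $\Z$-subalgebra $S\subset k$ and to pass
to the residue field $\kappa$ of a closed point of $\Spec S$. By generic
freeness, we may assume that any finite list of kernels, cokernels and
cotangent cohomology modules commutes with this operation. In particular, an
element of a finite module lies in a given submodule if all its reductions do.

\section{Lifting first order deformations}\label{lifting}

Let $(X,x)$ be a Gorenstein klt isolated singularity of dimension $n\ge3$, and
put $U=X\setminus\{x\}$.

\begin{defn}
For a good resolution $Y\to X$ and a divisor $D$ supported on $E$, set
\[
P_Y(D)=\operatorname{Im}\bigl(H^1(Y,\Theta_Y(-\log E)(D))\to
H^1(U,\Theta_U)=T^1_X\bigr).
\]
We define $T^+_X\subseteq T^1_X$ to be the sum of the submodules
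$P_Y(K_{Y/X})$ over all good resolutions. If $X$ has several singular points,
then $T^1_X$ is the direct sum of the local contributions, and we define
$T^+_X$ summand by summand.
\end{defn}

A generator of $\omega_X$ identifies $\Theta_Y(-\log E)(K_{Y/X})$ with
$\Omega^{n-1}_Y(\log E)(-E)$.

\begin{prop}\label{twisted}
Let $\sX=\Spec\sR\to\Spec A$ be a family over a $k$-variety, let $s$ be a
closed point whose fiber $X$ is klt, and let $\theta\in T^+_X$. Reduce to
characteristic $p\gg0$, then localize $A$ at $s$ and $\sR$ at the finite set
$\Sing X$. Let $\epsilon:F_*A\to\kappa$ be the $A$-linear map
$a\mapsto a(s)^{1/p}$.
\begin{enumerate}
\item[\textup{(1)}] The relative Frobenius map $\sR\otimes_AF_*A\to F_*\sR$
splits as a map of $\sR\otimes_AF_*A$-modules.
\item[\textup{(2)}] $\theta$ lies in the image of
$\epsilon_*:T^1(F_*A)\to T^1(\kappa)=T^1_X$.
\end{enumerate}
\end{prop}

\begin{proof}
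Localizing $\sR$ does not change $T^i(M)$ for $i\ge1$, since the non-smooth
locus is finite over the local ring $A$. Fix a generator $\omega$ of
$\omega_{\sX/A}$ and use it to identify vector fields with $(n-1)$-forms. We
may assume that $\theta$ comes from $H^1(Y,\Omega_Y^{n-1}(\log E)(-E))$ for one
resolution $Y\to X$ that is good over each singular point. Before reducing,
choose a $\mathbb Q$-divisor $\Delta$ with support $E$ and coefficients in
$(0,1)$ such that $-\Delta$ is ample. For $p\gg0$,
Theorem \ref{local vanishing} (1) and the equality
$H^0(Y,\omega_Y)=H^0(X,\omega_X)$ remain true. Serre vanishing, applied over
$S$, gives
\begin{equation}\label{Serre}
H^j(Y,\Omega^i_Y(\log E)(-\lceil p\Delta\rceil))=0\qquad(j\ge1).
\end{equation}

Let $B_Y^i$ and $Z_Y^i$ be the boundaries and cycles of
$F_*\bigl(\Omega_Y^\bullet(\log E)(-\lceil p\Delta\rceil)\bigr)$. Suppose that
$1\le i\le n$ and $i+j>n$. By \eqref{Serre}, $H^j(B_Y^i)$ injects into
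$H^{j+1}(Z_Y^{i-1})$, which is a quotient of $H^{j+1}(B_Y^{i-1})$ by
Theorem \ref{local vanishing} (1). Since $B^0_Y=0$, induction on $i$ gives
$H^j(B^i_Y)=0$. The vanishing of $H^1(B^n_Y)$ and $H^2(B^{n-1}_Y)$, together
with \eqref{Serre}, shows that the maps
\[
H^0(Z^n_Y)\to H^0(\omega_Y),\qquad
H^0(B_Y^n)\to H^1(Z_Y^{n-1})\to H^1(\Omega_Y^{n-1}(\log E)(-E))
\]
are surjective. Restrict to the smooth locus $U$ of $X$. We find that
$C:H^0(U,F_*\omega_U)\to H^0(U,\omega_U)$ is surjective and that
$\theta=\gamma(\sigma)$ for some $\sigma\in H^0(U,B^n)$.

Now put $\sR'=\sR\otimes_AF_*A$. Top forms on $\sU$ and $\sU'$ extend over the
non-smooth locus, so the relative Cartier operator is a map
$C:F_*\omega_{\sR/A}\to\sR'\omega$ of finite $\sR'$-modules, with kernel
$H^0(\sU',B^n)$. Its restriction to the closed fiber is the surjection just
found. By Nakayama's lemma $C$ is surjective, hence split. If
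$C(\eta)=\omega$, then $g\mapsto C(g\eta)/\omega$ is the splitting required in
(1). Moreover, the kernel of $C$ commutes with restriction to the closed
fiber, so $\sigma$ lifts to some $\tilde\sigma\in H^0(\sU',B^n)$. By
\eqref{punctured}, $\gamma(\tilde\sigma)$ is an element of $T^1(F_*A)$, and it
restricts to $\theta$.
\end{proof}

\begin{cor}\label{smooth base}
Let $\sX\to\Spec A$ be a family over a $k$-variety, and let $s$ be a smooth
closed point whose fiber $X$ is klt. Then $T^+_X$ is contained in the image of
$T^1(A)\to T^1_X$.
\end{cor}

\begin{proof}
We may check this after reduction and localization as above. Then $F_*A$ is a
free $A$-module, so $\epsilon$ factors through the surjection $A\to\kappa$.
Hence $\epsilon_*$ factors through $T^1(A)$.
\end{proof}

Over a singular base, versality supplies a substitute for the freeness of
$F_*A$.

\begin{prop}\label{singular base}
Let $\sX\to B=\Spec\Lambda$ be a versal family over $k$. Let
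$\nu:\Spec A\to B$ be a finite morphism from a normal variety which, outside a
closed subset of codimension at least $2$, is an open immersion into the
smooth locus of $B$. Let $\Sigma$ be an irreducible component of
$\Sing(\Spec A)$, and let $s\in\Sigma$ be a closed point whose fiber $X$ is
klt. Then
\[
T^+_X\subseteq\rho_0(T_s\Sigma),
\]
where $T_s\Sigma$ is the Zariski tangent space.
\end{prop}

\begin{proof}
Every derivation of $A$ preserves the prime ideal $I$ of $\Sigma$, by
Seidenberg's theorem \cite{Se}. We spread out over $S$ so that this property
and the hypotheses on $A$ and $\nu$ hold on all closed fibers. By
Lemma \ref{open}, we may also assume that the model of the family over
$\Lambda_S$ is versal over $S$. We now reduce, pull the family back to $A$,
and localize as in Proposition \ref{twisted}. Let $B^\circ\subseteq\Spec A$ be
the preimage of the smooth locus of $\Lambda_S$ over $S$. Its complement has
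codimension at least $2$.

We first show that $A$ is $F$-split. Lift $S\to\kappa$ to $S\to W_2(\kappa)$.
Then $W_2(A)$ is a square-zero extension of the $S$-algebra $A$ by $F_*A$.
Following \cite{AZ}, push out the square-zero extension
\[
0\to F_*\sR\to W_2(\sR)\to\sR\to0
\]
along the retraction $F_*\sR\to\sR\otimes_AF_*A$ of
Proposition \ref{twisted} (1). The result is a $W_2(A)$-algebra that is an
extension of $\sR$ by $\sR\otimes_AF_*A$, and the induced map
$F_*A\to\sR\otimes_AF_*A$ is the natural one. It is therefore a flat lift of
$\sR$. Since $\rho_1$ is injective for $M=F_*A$, the map $\Lambda_S\to A$
lifts to an $S$-algebra map $\Lambda_S\to W_2(A)$.

The ring $\Lambda_S\otimes_SW_2(\kappa)$ defines a flat lift $B^\circ_2$ of
$B^\circ$, and we obtain a map $\sO_{B^\circ_2}\to W_2\sO_{B^\circ}$. Compose
it with the ring homomorphism
\[
W_2\sO_{B^\circ}\to\sO_{B_2^\circ},\qquad
(a_0,a_1)\mapsto\tilde a_0^{\,p}+p\tilde a_1,
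\]
where tildes denote arbitrary lifts. This gives a lift of Frobenius to
$B_2^\circ$. Such a lift splits the Cartier operator in every degree, and the
splitting in top degree shows that $B^\circ$ is globally $F$-split
(see \cite{BTLM}). As $A$ is normal, we get an $A$-linear map
$\tau:F_*A\to A$ with $\tau(1)=1$.

Let $\theta$ be the reduction of an element of $T^+_X$. By
Proposition \ref{twisted} (2) and the surjectivity of $\rho_0$, there is a
derivation $\delta:\Lambda_S\to F_*A$ with
$\theta=\rho_0(\epsilon\circ\delta)$. It defines a derivation on $B^\circ$,
and so extends to a derivation $A\to F_*A$ by normality. Suppose that
$\epsilon\delta(a)\ne0$ for some $a\in I$. Then $\delta(a)$ is a unit of the
ring $F_*A$, and
\[
f\longmapsto\tau\bigl(\delta(a)^{-1}\delta(f)\bigr)
\]
is a derivation of $A$ that sends $a$ to $1$. This is impossible, as
derivations preserve $I$. Hence $\epsilon\circ\delta\in T_s\Sigma$. The
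assertion thus holds for all reductions, and therefore over $k$.
\end{proof}

\section{Unobstructedness of smoothable singularities}\label{unobstructed}

The following lemma is where the log canonical threshold enters.

\begin{lem}\label{socle}
Let $(X,x)$ be a Gorenstein klt isolated singularity of dimension $n\ge3$, and
let $\fa$ be an $\m_x$-primary ideal. Let $\pi:Y\to X$ be a good resolution
with $\fa\sO_Y=\sO_Y(-G)$, and assume that $K_{Y/X}\ge2G$. If
$\theta\in T^1_X$ satisfies $\fa\theta\subseteq P_Y(G)$, then
$\theta\in T^+_X$.
\end{lem}

\begin{proof}
Let $y$ be a general linear combination of generators of $\fa$. Put
$H=\{y=0\}$ and write $\pi^*H=H'+G$. Then $H'+E$ has simple normal crossings,
$(H,x)$ is a Gorenstein isolated singularity, and $H'\to H$ is a good
resolution. Since $K_{H'/H}=(K_{Y/X}-G)|_{H'}\ge0$, the singularity of $H$ is
rational. Put $\sA=\Theta_Y(-\log E)(K_{Y/X})$. The normal bundle sequence of
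$H'$ gives
\[
0\to\Theta_{H'}(-\log E)\otimes\omega_{H'}\to\sA(H')|_{H'}
\to\omega_{H'}\otimes\sO_Y(H')\to0 .
\]

By duality, $H^1_E$ of the first term is dual to
$H^{n-2}(H',\Omega^1_{H'}(\log E))$, which vanishes by
Theorem \ref{local vanishing} (2). The last term is the line bundle of the
effective exceptional divisor $(K_{Y/X}-2G)|_{H'}$, so its sections over
$H'\setminus E$ extend to $H'$. Its $H^1$ vanishes by the relative
Kawamata--Viehweg theorem, because $H'$ is $\pi$-nef. Thus its $H^1_E$
vanishes too. We conclude that $H^1_E(\sA(H')|_{H'})=0$, so that
$H^2_E(\sA)\to H^2_E(\sA(H'))$ is injective.

Multiplication by $y$ is an isomorphism $\sA(H')\cong\sA(-G)$. Hence
\[
y:H^2_E(\sA)\to H^2_E(\sA(-G))
\]
is injective. Now $y\theta\in P_Y(G)\subseteq P_Y(K_{Y/X}-G)$, so $y\theta$
has zero image in $H^2_E(\sA(-G))$. Therefore $\theta$ has zero image in
$H^2_E(\sA)$, which means that it comes from $H^1(Y,\sA)$.
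\end{proof}

\begin{rem}\label{equisingular}
Suppose that $(X,x)$ is defined over an algebraically closed extension $K$ of
$k$, and let $\partial\in\Der_k(K)$. The class $\rho_0(\partial)\in T^1_X$ is
represented by the base change of $X$ along $K\to K[\varepsilon]$,
$a\mapsto a+\partial(a)\varepsilon$. The same base change is a locally trivial
deformation of $(Y,E)$ for any good resolution $Y$. Hence
$\rho_0(\partial)\in P_Y(0)$ for \textit{every} good resolution.
\end{rem}

\begin{thm}\label{smoothable}
Let $(X,x)$ be a smoothable Gorenstein klt isolated singularity with
$c(X,x)>5/2$. Then $X$ is unobstructed.
\end{thm}

\begin{proof}
Note that $\dim X\ge3$. Let $\sX\to B=\Spec\Lambda$ be a versal family for
$(X,x)$. Apply Lemma \ref{lct} (4) over its non-smooth locus, which is finite
over $B$. After shrinking $B$, every singular point of every geometric fiber
is klt with $c>5/2$. Let $\nu:\Spec A\to B$ be the normalization of a reduced
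irreducible component through $0$ with smooth generic fiber, and put
$d=\dim A$. It suffices to show that $\nu^{-1}(\Sing B)$ is empty.

Suppose that it is not. Let $b$ be the generic point of one of its components
of smallest codimension $e$. For $M=\operatorname{Frac}A$ we have $T^2(M)=0$,
and hence $T^1(\Lambda/k,M)=0$. So $B$ is smooth at the generic point of our
component, and $e\ge1$. Choose a divisorial valuation ring $O$ of
$\operatorname{Frac}A$ dominating $A_b$, with residue field $\ell$.

\begin{cl}
The map $T^1(O)\to T^1(\ell)$ is surjective.
\end{cl}

The claim says that a uniformizer of $O$ acts injectively on $T^2(O)$. This
module is torsion, since the generic fiber is smooth, and so it is zero. By
versality $T^1(\Lambda/k,O)=0$, and therefore
$\Der_k(\Lambda,O)\to\Der_k(\Lambda,\ell)$ is surjective. The source is free
of rank $d$. Thus $\Omega_{B/k}$ is generated by $d$ elements at $\nu(b)$,
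a point that lies on a $d$-dimensional component. It follows that $B$ is
smooth at $\nu(b)$, a contradiction.

It remains to prove the claim. Let $K$ be an algebraic closure of $\kappa(b)$,
and let $X_K$ be the corresponding fiber. Write $T^1=T^1_{X_K}$ and
$T^+=T^+_{X_K}$. We consider two submodules of $T^1$:
\[
N=\operatorname{Im}\bigl(T^1(A_b)\otimes_{A_b}K\to T^1\bigr),\qquad
N_0=\sO_{X_K}\cdot\rho_0(\Der_k(K)).
\]
The claim holds if $N=T^1$. Lemma \ref{lct} (3), Lemma \ref{socle} and
Remark \ref{equisingular} give the following statement.
\begin{itemize}
\item[$(\star)$] Let $\theta\in T^1$ be supported at one point. If the ideal
$(N_0:\theta)$ has colength at most $2$, then $\theta\in T^+$.
\end{itemize}
The map $A\to K$ defines a closed point $s$ of $\Spec(A\otimes_kK)$ with fiber
$X_K$, so we can apply the results of \S\ref{lifting} over the field $K$.

\medskip
\noindent\textit{Case 1: $e=1$.}
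Here $A_b$ is a discrete valuation ring, and $T^+\subseteq N$ by
Corollary \ref{smooth base}. Let $J$ be the image of
$\Der_k(\Lambda,A_b)\otimes K$ in $\Der_k(\Lambda,K)$. Then $\dim_KJ\le d$,
and $N=\rho_0(J)$ by versality. Derivations of $\kappa(b)$ lift to $A_b$, and
$K$ is algebraic over $\kappa(\nu(b))$. Hence $J$ contains $\Der_k(K)$ as a
subspace of dimension $d-1$. It follows that $N_0\subseteq N$ and that $N/N_0$
has length at most $1$.

If $N\ne T^1$, choose a singular point $z\in X_K$ and an element
$\theta\in T^1\setminus N$ supported at $z$ with $\m_z\theta\subseteq N$. Then
$(N_0:\theta)$ has colength at most $2$. By $(\star)$ we get
$\theta\in T^+\subseteq N$, which is absurd. Thus $N=T^1$.

\medskip
In the remaining cases $e\ge2$. Then $\nu$ satisfies the hypothesis of
Proposition \ref{singular base}, and $\Der_k(\Lambda,A)=\Der_k(A)$ by
normality.

\medskip
\noindent\textit{Case 2: $A_b$ is not regular.}
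Since $\Sing(\Spec A)\subseteq\nu^{-1}(\Sing B)$, the closure $\Sigma$ of $b$
is a component of $\Sing(\Spec A)$. The tangent space of $\Sigma\otimes_kK$ at
$s$ is $\Der_k(K)$. Proposition \ref{singular base} therefore gives
$T^+\subseteq N_0$. By $(\star)$, the socle of $T^1/N_0$ is zero, so
$N_0=T^1$. Applying $(\star)$ again, we get $T^+=T^1$. The claim now follows
from Corollary \ref{smooth base}, applied over $\bar\ell$ to a smooth variety
of which $O$ is a local ring.

\medskip
\noindent\textit{Case 3: $A_b$ is regular and $e\ge2$.}
We show that $N=T^1$ at a given singular point $z\in X_K$, by comparing $X_K$
with a general linear section of the total space.

Choose $u_1,\dots,u_{d-e}\in A$ whose residues form a transcendence basis of
$\kappa(b)$ over $k$. Then $\Spec(A\otimes_{k[u]}K)$ is smooth of dimension
$e$ over $K$ at the point defined by $A\to K$. Let $W$ be the total space of
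the family over it, and put $R=\sO_{W,z}$. The map
$\rho_0:\Der_k(A_b)\to T^1(A_b)$ is surjective, so the transitivity sequence
shows that the total space $\sX\otimes_\Lambda A_b$ has vanishing $T^1$ over
$k$. The ring $R$ is ind-\'etale over a local ring of this total space. Hence
$T^i(R/k,-)$ is computed by a complex $C^\bullet$ of finite free $R$-modules,
and
\[
T^1(R/k,R)=H^1(C^\bullet)=0 .
\]
Put $Q=\Coker(C^1\to C^2)$. Then $T^1(R/k,M)=\operatorname{Tor}_1^R(Q,M)$ for
all $M$, and $Q$ is free on the regular locus of $R$.

Call $t=(t_1,\dots,t_e)$ \textit{admissible} if it is a regular sequence in
$\m_z$ and $X_t=\{t=0\}\subseteq W$ is smooth in a punctured neighborhood of
$z$. Write $R_t=R/(t)$. The transitivity sequences give surjections
\[
T^1_{X_t}=T^1(R_t/K,R_t)\to T^1(R_t/k,R_t)\to T^1(R/k,R_t).
\]
The kernel $N_t$ of their composite is generated by $\rho_0(\Der_k(K))$ and by
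the Kodaira--Spencer classes of $\partial/\partial t_1,\dots,
\partial/\partial t_e$ for the morphism $t:W\to\mathbb A^e_K$. Now
$\operatorname{Tor}_1^R(Q,R_t)=0$ if and only if $t$ is $Q$-regular. At every
non-maximal prime containing $(t)$, the module $Q$ is free and has depth at
least $e$. Therefore
\begin{equation}\label{depth}
N_t=T^1_{X_t}\quad\Longleftrightarrow\quad\depth_RQ\ge e ,
\end{equation}
a condition that does not depend on $t$. A regular system of parameters of the
base is admissible. For this choice $X_t=X_K$ near $z$, and $N_t$ is contained
in $N$ because $\Der_k(A_b)\otimes K=\Der_k(A_b,K)$. So it is enough to prove
$N_t=T^1_{X_t}$ for one admissible $t$.

Take for $t_1,\dots,t_e$ general linear combinations of generators of $\m_z$.
They are admissible, since $\dim\Sing W\le e$. Let $W'\to W$ be a log
resolution of $\m_z$ obtained by blowing up an ideal cosupported on
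$\Sing W\cup\{z\}$. Let $E'$ be its exceptional divisor, and write
$\m_z\sO_{W'}=\sO_{W'}(-G')$. Lemma \ref{lct} (2) gives $c(W,z)>e+2$, so
$K_{W'/W}\ge(e+2)G'$. The $t_i$ are general sections of the globally generated
line bundle $\sO_{W'}(-G')$. Their common zero scheme $Y$ is a good resolution
of $(X_t,z)$ with exceptional divisor $E=E'|_Y$. Putting $G=G'|_Y$, we have
\[
\m_z\sO_Y=\sO_Y(-G),\qquad K_{Y/X_t}=(K_{W'/W}-eG')|_Y\ge2G .
\]
The Kodaira--Spencer classes of the $\partial/\partial t_i$ come from the
images of the standard basis under the connecting map of the twisted normal
bundle sequence
\[
0\to\Theta_Y(-\log E)(G)\to\Theta_{W'}(-\log E')(G')|_Y\to\sO_Y^{\oplus e}\to0 .
\]
Together with Remark \ref{equisingular}, this shows that
$N_t\subseteq P_Y(G)$.

On the other hand, $t:W\to\mathbb A^e_K$ becomes a family after an \'etale
base change and after shrinking $W$. By Corollary \ref{smooth base},
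$T^+_{X_t}$ lies in the image of $T^1(R/K[t],R)$. The map from this module to
$T^1(R/k,R_t)$ factors through $T^1(R/k,R)=0$. Hence
\[
T^+_{X_t}\subseteq N_t\subseteq P_Y(G).
\]
Lemma \ref{socle}, with $\fa=\m_z$, now shows that the socle of
$T^1_{X_t}/N_t$ is zero. Thus $N_t=T^1_{X_t}$, and the claim is proved.
\end{proof}

\section{Vanishing of cotangent cohomology and extensions of Fano manifolds}

A general hyperplane section of an isolated singularity is always smoothable.
This allows us to remove the smoothability assumption.

\begin{thm}\label{vanishing}
Let $(X,x)$ be a klt isolated singularity. Then $T^i_X=0$ for every integer
$i$ with $2\le i<c(X,x)-3/2$.
\end{thm}

\begin{proof}
Let $(\tilde X,\tilde x)\to(X,x)$ be the index one cover. It is \'etale
outside $x$, and $\tilde X$ is Gorenstein and klt with
$c(X,x)\le c(\tilde X,\tilde x)\le\dim X$. In particular $i\le\dim X-2$, so
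$T^i_X=H^i(X\setminus\{x\},\Theta_X)$ is a direct summand of
$T^i_{\tilde X}$. We may thus assume that $X=\Spec R$ is Gorenstein.

Let $t\in\m_x$ be general and $H=\{t=0\}$. Then $(H,x)$ is a smoothable
Gorenstein klt isolated singularity, and $c(H,x)>i+1/2$ by
Lemma \ref{lct} (1). Since $T^i_X$ has finite length, it suffices to show that
$t$ acts injectively on it. We use induction on $i$.

Let $i=2$. We regard $X$ as a deformation of $H$ over $k[t]$ and write
$T^j(M)=T^j(R/k[t],R\otimes M)$, so that $T^2(k[t])=T^2_X$. Fix $m\ge1$. Any
$\theta\in T^1_H$ glues with $R/t^mR$ to a deformation of $H$ over
$k[t]/(t^m)\times_kk[\varepsilon]$. By Theorem \ref{smoothable}, this lifts to
$k[t,\varepsilon]/(t^m,\varepsilon^2)$. Hence $T^1(k[t]/(t^m))\to T^1(k)$ is
surjective. Comparing the long exact sequences for multiplication by $t^m$ and
by $t$, we obtain
\[
\Ker(t:T^2_X\to T^2_X)=t^{m-1}\Ker(t^m:T^2_X\to T^2_X).
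\]
The right side is zero for large $m$.

Let $i\ge3$. Then $T^{i-1}(R/k,R/tR)$ is a quotient of $T^{i-1}_H$, which
vanishes by induction. Hence $t$ is injective on $T^i_X$.
\end{proof}

\begin{cor}\label{Fano}
Let $V$ be a Fano manifold and $L$ a globally generated line bundle with
$\omega_V^{-1}\cong L^r$, where $r\ge4$. Let
$X=\Spec\bigoplus_{m\ge0}H^0(V,L^m)$, and let $2\le i\le r-2$. Then $T^i_X=0$.
If $V$ is not a projective space, then
\[
H^i(V,\Theta_V\otimes L^m)=0\quad\text{for all }m\in\Z .
\]
\end{cor}

\begin{proof}
The total space $Y$ of $L^{-1}$ resolves the vertex $x$ of the Gorenstein cone
$X$. If $E$ is the zero section, then $K_{Y/X}=(r-1)E$ and
$\m_x\sO_Y=\sO_Y(-E)$. Thus $c(X,x)=r$, and Theorem \ref{vanishing} gives
$T^i_X=0$.

The $\mathbb G_m$-bundle $X\setminus\{x\}\to V$ gives exact sequences
\[
(T^i_X)_m\to H^i(V,\Theta_V\otimes L^m)\to H^{i+1}(V,L^m).
\]
If $V$ is not a projective space, then $r\le\dim V$ by the Kobayashi--Ochiai
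theorem. Hence $i+1<\dim V$, and the last group is zero by Kodaira vanishing.
\end{proof}

We now prove the converse of Theorem \ref{ZL} (1).

\begin{thm}\label{extension}
Let $V\subsetneq\PP^N$ be a smooth nondegenerate projectively normal variety,
not a quadric, with $\omega_V\cong\sO_V(-r)$ and $r\ge4$. Put
$\alpha=\alpha(V)$.
\begin{enumerate}
\item[\textup{(1)}] One has $\alpha=-\chi(V,\Theta_V(-1))$, and $V$ is
extendable if and only if $\alpha>0$.
\item[\textup{(2)}] If $\alpha>0$, then $V$ is a linear section of an
arithmetically Gorenstein variety $V'\subset\PP^{N+\alpha}$ of dimension
$\dim V+\alpha$ that is not a cone. If moreover
$H^0(\mathcal N_{V/\PP^N}(-2))=0$, then $V$ is $m$-extendable exactly for
$1\le m\le\alpha$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $H^0(\Theta_V(-1))=0$ and $\alpha=h^1(\Theta_V(-1))$ by
\cite[Proposition 2.1]{Lo} and its proof. Since
$\Theta_V(-1)\cong\Omega_V^{\dim V-1}(r-1)$, its cohomology in degrees at
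least $2$ vanishes by the Akizuki--Nakano theorem. This gives the formula for
$\alpha$. By Theorem \ref{ZL} (1), it remains to construct an arithmetically
Gorenstein $m$-step extension for each $1\le m\le\alpha$.

Let $X=\Spec R$ be the cone over $V$. Choose $m$ linearly independent elements
of $(T^1_X)_{-1}\cong H^1(\Theta_V(-1))$. They define a graded first order
deformation of $R$ with parameters $t_1,\dots,t_m$ of degree one. Since
$T^2_X=0$, it lifts to all orders as a graded deformation. The lifts stabilize
in each degree, so we obtain a flat graded $k[t_1,\dots,t_m]$-algebra $R'$
with $R'/(t_1,\dots,t_m)=R$. Like $R$, it is a Gorenstein domain generated in
degree one. Thus $V'=\operatorname{Proj}R'\subset\PP^{N+m}$ has $V$ as its
section by $\PP^N$.

Suppose that $V'$ is a cone with vertex $v$. Then $v\notin\PP^N$, because $V$
is smooth and not linear. The section of $V'$ by the span of $\PP^N$ and $v$
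is then the cone over $V$. So the deformation is trivial in the direction of
$v$, contrary to the linear independence of the chosen elements.
\end{proof}

\begin{rem}
Some lower bound on the index is necessary in Corollary \ref{Fano}. The
anticanonical cone over the del Pezzo surface of degree $6$, for which $r=1$,
is smoothable and obstructed \cite{Al}. For any $r\ge2$, let
$Z\subset\PP^{2r-1}$ be a smooth hypersurface of degree $r$, and put
$V=\PP^{r-1}\times Z$ and $L=\sO(1,1)$. Then $\omega_V^{-1}\cong L^r$, and
$H^r(V,\Theta_V\otimes L^{-r})$ contains
\[
H^{r-1}(\PP^{r-1},\sO(-r))\otimes H^1(Z,\Theta_Z(-r))\neq0 .
\]
So the range $i\le r-2$ can be enlarged by at most one.
\end{rem}

\begin{ques}
In the setting of Corollary \ref{Fano}, but with $r\ge3$, does $T^{r-1}_X$
vanish? In particular, is the cone unobstructed when $r=3$?
Theorem \ref{smoothable} gives unobstructedness when the cone is smoothable.
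\end{ques}

\end{document}
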